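\documentclass[11pt, letterpaper]{amsart}
\usepackage{amssymb, hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Real}{\mathbb R}
\newcommand{\Natural}{\mathbb N}
\newcommand{\Lb}{\mathbb L}
\newcommand{\lz}{\Lb^0}
\newcommand{\lzp}{\lz_+}
\newcommand{\cz}{c_{00}}
\newcommand{\czp}{c_{00}^+}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\bx}{\mathbf x}
\newcommand{\bz}{\mathbf z}
\newcommand{\dfn}{\, := \,}
\newcommand{\such}{\ | \ }
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\inner}[2]{\langle #1, #2 \rangle}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[An atomic quasi-Banach space]{Closed subspaces and local convexity: an atomic quasi-Banach space}
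\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An infinite-dimensional complete metrizable topological vector space is called atomic if all its proper closed subspaces are finite-dimensional. The Hahn--Banach theorem excludes locally convex examples, and it is a long-standing problem whether there are any examples at all. For every $\epsilon > 0$, we construct an atomic quasi-Banach space $\X$ in which the triangle inequality holds up to the factor $1 + \epsilon$. We also determine all closed subspaces of the finite powers of $\X$. It follows that $\X$ is rigid, that its complexification is atomic, and that it admits no non-zero continuous linear map into $\lz$. The building blocks of the construction are optimal values of expected logarithms over convex, solid and bounded subsets of $\lzp$.
\end{abstract}

\maketitle

\section*{Introduction}

Much of linear analysis rests on local convexity, through the Hahn--Banach theorem. The space $\lz$ of random variables over a non-atomic probability space, with the topology of convergence in probability, is the standard example of a space where this tool is missing: it carries no continuous linear functional except zero. One response is to look for parts of the space on which local convexity survives. Kardaras \cite{Kar14}, continuing \cite{KZ13}, proved that the topology of a convex, solid and bounded subset of $\lzp$ is locally convex exactly when the set is uniformly integrable under some equivalent probability. This line of work is pursued in \cite{GLX19}.

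Behind such results lies a basic question: which consequences of the Hahn--Banach theorem remain true when local convexity is dropped? The extension theorem itself does not, since it characterizes the locally convex spaces among \emph{F-spaces}, that is, complete metrizable topological vector spaces \cite{Kal74}. One of its weakest consequences is that every infinite-dimensional space has a proper closed subspace of infinite dimension. The space $\lz$ has plenty of these, in spite of its trivial dual. An infinite-dimensional F-space with no such subspace is called \emph{atomic}; equivalently, every infinite linearly independent set has dense span. The \emph{atomic space problem} asks whether an atomic F-space exists, and in particular whether there is an atomic quasi-Banach space. We refer to \cite{KPR84}, \cite{Kal95} and \cite{Kal03} for its background.

To our knowledge the problem has remained open, and the closest results are the following two. Reese \cite{Ree92} constructed an ``almost atomic'' F-space. It contains finite-dimensional subspaces $V_n$, with dimensions tending to infinity, such that any choice of vectors $x_n \in V_n$, infinitely many of them non-zero, has dense span. Kalton \cite{Kal95} solved the basic sequence problem by constructing a quasi-Banach space in which one fixed line is contained in every closed subspace of infinite dimension. The quotient of Kalton's space by this line is $\ell^1$, so the space has as many closed subspaces of infinite dimension as $\ell^1$ does.

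The first main result of this paper solves the atomic space problem. Atomic quasi-Banach spaces exist, and an arbitrarily small violation of the triangle inequality is enough to produce them. The second main result says that the space $\X$ we construct has no hidden closed linear relations either. Up to a finite-dimensional summand, each closed subspace of $\X^d$ is the solution set of a system of linear equations with scalar coefficients.

The construction has two parts. The first starts from the objects studied in \cite{Kar14}, namely convex, solid and bounded subsets of $\lzp$, here over a countable probability space. The optimal expected logarithm over such a set is an almost affine function of the probability used to compute it. From these functions we build a sequence of almost linear functionals on $\ell^1$ with the following property: on every block subspace, any prescribed member of the sequence can be made to deviate strongly from linearity, while all the others stay under control. This part extends Kalton's construction of a single functional \cite{Kal95} and, like it, uses ideas of Schlumprecht \cite{Sch91}, Gowers and Maurey \cite{GM93}, Gowers \cite{Gow94}, and Odell and Schlumprecht \cite{OS94}. In the second part, the deviations are fed back into the space itself by a small compact operator with dense range. As a result, every vector plays the role of Kalton's exceptional line. The simultaneous control and the feedback are the new ingredients. Apart from the Aoki--Rolewicz theorem and elementary facts, the proofs of both main results are self-contained.

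\smallskip

Section \ref{sec: setup} fixes terminology and records what is needed about expected logarithms. Section \ref{sec: atomic} is devoted to the first main result, Theorem \ref{thm: atomic}. The second main result, Theorem \ref{thm: powers}, is proved in Section \ref{sec: powers}, which also discusses consequences and the relation with $\lz$. The functionals used in Section \ref{sec: atomic} are constructed in Appendix \ref{sec: proof}.

\section{Set-Up and Terminology} \label{sec: setup}

Vector spaces are real unless stated otherwise. A \textsl{quasi-seminorm with constant $\kappa \geq 1$} is a non-negative function satisfying $\norm{\lambda z} = |\lambda| \norm{z}$ and $\norm{z + z'} \leq \kappa (\norm{z} + \norm{z'})$. It is a \textsl{quasi-norm} if it vanishes only at zero, and a complete quasi-normed space is a \textsl{quasi-Banach space}. We use the Aoki--Rolewicz theorem \cite[Chapter 1]{KPR84} in the following form: if $\kappa \leq 2$, then
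\begin{equation} \label{eq: AR}
\norm{z_1 + \cdots + z_n}^{1/2} \leq 4 \sum_{i=1}^n \norm{z_i}^{1/2}.
\end{equation}
In particular, $\norm{\cdot}^{1/2}$ is equivalent to a subadditive function, and one can form the Hausdorff completion. For $z$ in the completion, take the infimum of $\liminf_n \norm{z_n}$ over all sequences in the original space converging to $z$. This makes the completion a quasi-Banach space with the same constant $\kappa$. On the original space the new function is equivalent to the old one and does not exceed it, and we use the same symbol for both.

Let $\cz$ be the space of finitely supported real sequences, $(e_n)_{n \in \Natural}$ its unit vectors, and $\czp$ its non-negative cone. Products, quotients, logarithms, and the positive and negative parts $x_+$ and $x_-$ are taken coordinatewise. We write $\inner{x}{y} = \sum_n x(n) y(n)$, and $A x$ for the restriction of $x$ to $A \subseteq \Natural$. Subsets of $\Natural$ are \textsl{successive} if each lies entirely to the left of the next, and vectors are successive if their supports are. For $\bx = (x^1, \ldots, x^d) \in \cz^d$, set $|\bx| \dfn \sum_l |x^l|$. A sequence $(\bx_i)_{i \in \Natural}$ in $\cz^d$ is a \textsl{normalized block sequence} if the vectors $|\bx_i|$ are successive and have $\ell^1$-norm one. A coefficient sequence $c = (c_i) \in \cz$ is \textsl{balanced} if $\sum_i c_i = 0$ and $\sum_i |c_i| = 1$. A map $F$ is \textsl{homogeneous} if $F(\lambda x) = \lambda F(x)$ for all $\lambda \in \Real$.

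A \textsl{lattice norm} is a norm $\rho$ on $\cz$ such that $\rho(e_n) = 1$ for all $n$, and $\rho(x) \leq \rho(y)$ whenever $|x| \leq |y|$. It satisfies $\norm{\cdot}_\infty \leq \rho \leq \norm{\cdot}_1$. Its dual norm is $\rho^*(g) \dfn \sup \set{\inner{g}{x} \such \rho(x) \leq 1}$. With the convention $0 \log 0 = 0$, define
\[
\Phi_\rho(y) \dfn \sup \set{\inner{y}{\log u} \such u \in \czp, \ \rho(u) \leq 1}, \quad y \in \czp.
\]
If $\Natural$ is given a probability with full support, the supremum is over a convex, solid and bounded subset of $\lzp$. For $\norm{y}_1 = 1$, the number $\Phi_\rho(y)$ is the largest expected logarithm available in that set under the probability $y$. In Banach space theory, $\Phi_\rho$ is known as the entropy function of $\rho$. Finally, for $y, w \in \czp$ with $\supp y \subseteq \supp w$, set
\[
H(y \, | \, w) \dfn \sum_{n \in \supp y} y(n) \Big( \log \frac{y(n)}{w(n)} \Big)_+ .
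\]
This quantity is non-decreasing in $y$.

The next facts are classical; compare \cite{Kal95} and \cite{OS94}. Statement (2) is Lozanovskii's factorization \cite{Loz69}. It is also the num\'eraire property of log-optimal elements \cite{Kar10} that is used in \cite{Kar14}.

\begin{prop} \label{prop: log}
Let $\rho$ be a lattice norm.
\begin{enumerate}
\item The map $\Psi_\rho(x) \dfn \Phi_\rho(x_+) - \Phi_\rho(x_-)$ is homogeneous on $\cz$, vanishes at each $e_n$, and satisfies
\[
\Big| \Psi_\rho \Big( \sum_{i=1}^n x_i \Big) - \sum_{i=1}^n \Psi_\rho(x_i) \Big| \leq \log(n+1) \sum_{i=1}^n \norm{x_i}_1.
\]
\item If $y \in \czp$ and $\norm{y}_1 = 1$, the supremum defining $\Phi_\rho(y)$ is attained at some $v$ with $\supp v = \supp y$. The vector $g = y / v$, set to zero off $\supp y$, satisfies $\rho^*(g) \leq 1$.
\item Let $y, u, g \in \czp$ with $\supp y \subseteq \supp (u g)$, and let $\alpha > 0$. Then
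\begin{align*}
\rho(u) \leq \alpha \ &\Longrightarrow \ \Phi_\rho(y) \geq \inner{y}{\log u} - \norm{y}_1 \log \alpha, \\
\rho^*(g) \leq \alpha \ &\Longrightarrow \ \Phi_\rho(y) \leq \inner{y}{\log u} + \norm{y}_1 \log \alpha + H(y \, | \, u g) + 1.
\end{align*}
\end{enumerate}
\end{prop}

\begin{proof}
The function $\Phi_\rho$ is finite, positively homogeneous and subadditive, and $\Phi_\rho(e_n) = 0$. In its definition one may restrict $u$ to $\supp y$. A maximizer therefore exists by compactness, and it is strictly positive on $\supp y$. Testing with the average of maximizers for $y_1, \ldots, y_k$ gives
\[
0 \leq \sum_{i=1}^k \Phi_\rho(y_i) - \Phi_\rho \Big( \sum_{i=1}^k y_i \Big) \leq (\log k) \sum_{i=1}^k \norm{y_i}_1.
\]
For (1), put $x = \sum_i x_i$ and apply this to the two decompositions $x_+ + \sum_i (x_i)_- = x_- + \sum_i (x_i)_+$ of a single vector, whose $\ell^1$-norm is at most $\sum_i \norm{x_i}_1$.

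For (2), let $w \in \czp$ with $\rho(w) \leq 1$. The right derivative at zero of $\lambda \mapsto \inner{y}{\log (v + \lambda(w - v))}$ equals $\inner{g}{w} - 1$, and it cannot be positive.

The first implication of (3) follows by testing with $u / \alpha$. For the second, let $v$ be a maximizer for $y$. On $\supp y$ we have
\[
\log \frac{v}{u} = \log \alpha + \log \frac{y}{u g} + \log \frac{v g}{\alpha y} \leq \log \alpha + \Big( \log \frac{y}{u g} \Big)_+ + \frac{v g}{\alpha y}.
\]
Multiply by $y$, sum, and use $\inner{g}{v} \leq \alpha$.
\end{proof}

\section{A Space in Which Every Infinite-Dimensional Subspace is Dense} \label{sec: atomic}

\subsection{The first main result}

We first state what is needed from the almost linear functionals mentioned in the Introduction.

\begin{prop} \label{prop: maps}
There exist homogeneous maps $F_t : \cz \to \Real$ and numbers $\beta_t \geq 2^t$, $t \in \Natural$, with the following properties.
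\begin{enumerate}
\item $F_t(e_n) = 0$ for all $t$ and $n$. For each $x \in \cz$, $F_t(x) = 0$ for all large $t$.
\item $|F_t(x + x') - F_t(x) - F_t(x')| \leq \norm{x}_1 + \norm{x'}_1$ for all $t$, $x$ and $x'$.
\item Let $d \in \Natural$, and let $(\bx_i)_{i \in \Natural}$ be a normalized block sequence in $\cz^d$. For $c \in \cz$ and $s \in \Natural$, set
\[
D_s(c) \dfn \Big( F_s \Big( \sum_i c_i x_i^l \Big) - \sum_i c_i F_s(x_i^l) \Big)_{1 \leq l \leq d} \in \Real^d.
\]
Then there are balanced sequences $c^t$, $t \in \Natural$, such that $\norm{D_s(c^t)}_\infty \leq \beta_s$ whenever $s \neq t$, while $\lim_{t \to \infty} \beta_t^{-2} \norm{D_t(c^t)}_\infty = \infty$.
\end{enumerate}
\end{prop}

The proof is the technical part of the paper, and is given in Appendix \ref{sec: proof}. In the rest of this section we deduce the following.

\begin{thm} \label{thm: atomic}
For every $\epsilon \in (0, 1]$ there exists a separable, infinite-dimensional quasi-Banach space $\X$ such that:
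\begin{enumerate}
\item $\norm{z + z'} \leq (1 + \epsilon) (\norm{z} + \norm{z'})$ for all $z, z' \in \X$.
\item Every proper closed subspace of $\X$ is finite-dimensional.
\end{enumerate}
\end{thm}

\subsection{The space} \label{subsec: space}

Fix $\epsilon \in (0,1]$, and define $F : \cz \to \cz$ by $F(x) \dfn (\epsilon F_t(x))_{t \in \Natural}$. Then
\begin{equation} \label{eq: ql}
\norm{F(x + x') - F(x) - F(x')}_\infty \leq \epsilon (\norm{x}_1 + \norm{x'}_1).
\end{equation}
Hence $\nu(x) \dfn \norm{x}_1 + \norm{F(x)}_\infty$ is a quasi-norm on $\cz$ with constant $1 + \epsilon$. Let $(q_t)_{t \in \Natural}$ list the vectors $q \in \cz$ with rational coordinates and $\nu(q) \leq 1$, each of them infinitely often. Define a linear map $K$ and a homogeneous map $S$ on $\cz$ by
\[
K a \dfn \frac{1}{128} \sum_t \frac{a(t)}{\beta_t^2} \, q_t, \qquad S(x) \dfn x + K F(x).
\]
By \eqref{eq: AR} and $\beta_t \geq 2^t$,
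\begin{equation} \label{eq: K}
\nu(K a) \leq \frac{1}{8} \Big( \sum_t \frac{|a(t)|^{1/2}}{\beta_t} \Big)^2 \leq \frac{\norm{a}_\infty}{8}.
\end{equation}
For $z \in \cz$, set
\begin{equation} \label{eq: norm}
\norm{z} \dfn \inf \set{\norm{x}_1 + \norm{a}_\infty \such x, a \in \cz, \ z = S(x) + K a}.
\end{equation}
Taking $x = z$ and $a = - F(z)$ shows that $\norm{z} \leq \nu(z)$. By \eqref{eq: ql},
\begin{equation} \label{eq: S}
S(x) + S(x') = S(x + x') + K b \quad \text{for some $b$ with } \norm{b}_\infty \leq \epsilon (\norm{x}_1 + \norm{x'}_1).
\end{equation}
Therefore \eqref{eq: norm} is a quasi-seminorm with constant $1 + \epsilon$. Let $\X$ be the corresponding Hausdorff completion of $\cz$. It is a quasi-Banach space satisfying statement (1) of Theorem \ref{thm: atomic}, and the rational vectors of $\cz$ are dense in it. We must check that it has not collapsed.

\begin{lem} \label{lem: nontrivial}
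The quasi-seminorm \eqref{eq: norm} satisfies $\norm{x}_1 / 2 \leq \norm{S(x)} \leq \norm{x}_1$ for all $x \in \cz$. The space $\X$ is infinite-dimensional.
\end{lem}

\begin{proof}
The upper bound is immediate. For the lower bound, suppose that $S(x) = S(x') + K a$. Then $x' = x + K b$, where $b \dfn F(x) - F(x') - a$. By \eqref{eq: ql} and \eqref{eq: K},
\[
\norm{b}_\infty \leq \norm{a}_\infty + \norm{F(K b)}_\infty + \norm{x}_1 + \norm{K b}_1 \leq \norm{a}_\infty + \norm{x}_1 + \frac{\norm{b}_\infty}{8}.
\]
It follows that
\[
\norm{x}_1 \leq \norm{x'}_1 + \frac{\norm{b}_\infty}{8} \leq \norm{x'}_1 + \frac{\norm{a}_\infty + \norm{x}_1}{7}.
\]
Thus $\norm{x}_1 \leq 2 (\norm{x'}_1 + \norm{a}_\infty)$, which proves the lower bound.

Now take $x = e_n - e_m$ with $n \neq m$. Then $\norm{F(x)}_\infty \leq 2$, so $\norm{K F(x)} \leq 1/4$ by \eqref{eq: K}. We obtain $1 \leq \norm{S(x)} \leq 2 (\norm{x} + 1/4)$, that is, $\norm{e_n - e_m} \geq 1/4$. The sequence $(e_n)$ is therefore bounded in $\X$ and has no convergent subsequence.
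\end{proof}

\subsection{Subspaces of infinite dimension}

We work in $\X^d$, since this requires no extra effort and is needed in Section \ref{sec: powers}. The space $\X^d$ carries the sum of the coordinate quasi-norms, and $S$ acts on $\cz^d$ coordinatewise. For $v \in \Real^d$ and $z \in \X$, write $v \otimes z \dfn (v_1 z, \ldots, v_d z)$.

\begin{lem} \label{lem: blocks}
Let $\Y$ be an infinite-dimensional subspace of $\X^d$. Then there exist a normalized block sequence $(\bx_i)$ in $\cz^d$, a sequence $(\bz_i)$ in $\Y$, and $\mathbf h \in \X^d$ such that $\norm{S(\bx_i) - \bz_i - \mathbf h} \leq 4^{-i}$ for all $i$.
\end{lem}

\begin{proof}
By the first inequality in \eqref{eq: K}, the tails of the series defining $K a$ are uniformly small when $\norm{a}_\infty$ stays bounded. Hence $K$ maps $\norm{\cdot}_\infty$-bounded sets to totally bounded subsets of $\X$.

The map $S$ sends every $\norm{\cdot}_1$-Cauchy sequence $(x_i)$ to a totally bounded one. Indeed, for fixed $j$, \eqref{eq: S} gives $S(x_i) = S(x_j) + S(x_i - x_j) + K b_i$ with $\sup_i \norm{b_i}_\infty < \infty$. When $j$ is large, the middle term is uniformly small for $i \geq j$.

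Since $\Y$ is infinite-dimensional, its unit ball is not totally bounded. Choose a bounded sequence $(\bz_i)$ in $\Y$ with no Cauchy subsequence. By the density of $\cz$ and \eqref{eq: norm}, there is an $\ell^1$-bounded sequence $(\mathbf w_i)$ in $\cz^d$ such that $(S(\mathbf w_i) - \bz_i)$ is totally bounded. Pass to a subsequence along which $(\mathbf w_i)$ converges coordinatewise; the limit lies in $(\ell^1)^d$. By the gliding hump argument, along a further subsequence we can write $\mathbf w_i = \mathbf w'_i + \bx_i$, where $(\mathbf w'_i)$ is $\ell^1$-Cauchy and the vectors $|\bx_i|$ are successive. By \eqref{eq: S} and the previous two paragraphs, $(S(\bx_i) - \bz_i)$ is totally bounded.

We may thus assume that $(S(\bx_i) - \bz_i)$ converges, and that the $\ell^1$-norms $\lambda_i$ of $|\bx_i|$ converge. The limit of $(\lambda_i)$ is positive, since otherwise $(\bz_i)$ would converge. Divide $\bx_i$ and $\bz_i$ by $\lambda_i$, and pass to a last subsequence to obtain the stated rate.
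\end{proof}

\begin{prop} \label{prop: capture}
Let $\Y$ be an infinite-dimensional closed subspace of $\X^d$. For every $z \in \X$ there exists $v \in \Real^d$ with $\norm{v}_\infty = 1$ and $v \otimes z \in \Y$.
\end{prop}

\begin{proof}
Take $(\bx_i)$, $(\bz_i)$ and $\mathbf h$ from Lemma \ref{lem: blocks}, and then the balanced sequences $c^t$ from Proposition \ref{prop: maps}(3). The definition of $S$ gives
\begin{equation} \label{eq: key}
S \Big( \sum_i c_i^t \bx_i \Big) - \sum_i c_i^t S(\bx_i) = \frac{\epsilon}{128} \sum_s \beta_s^{-2} D_s(c^t) \otimes q_s.
\end{equation}
We bound all terms except the one with $s = t$, uniformly in $t$. The first term on the left has quasi-norm at most one. Since $\sum_i c_i^t = 0$,
\[
\sum_i c_i^t S(\bx_i) - \sum_i c_i^t \bz_i = \sum_i c_i^t \big( S(\bx_i) - \bz_i - \mathbf h \big),
\]
so \eqref{eq: AR} shows that the second term on the left is within distance $16$ of $\Y$. On the right, we have $\norm{D_s(c^t)}_\infty \leq \beta_s$ for $s \neq t$. By \eqref{eq: K}, each of the $d$ coordinates of the sum over $s \neq t$ has quasi-norm at most $(\sum_s \beta_s^{-1/2})^2 / 8 \leq 1$.

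Consequently, the distance from $\beta_t^{-2} D_t(c^t) \otimes q_t$ to $\Y$ is bounded in $t$. For large $t$, set $v^t \dfn D_t(c^t) / \norm{D_t(c^t)}_\infty$. Since $\beta_t^{-2} \norm{D_t(c^t)}_\infty \to \infty$, the distance from $v^t \otimes q_t$ to $\Y$ tends to zero.

Fix a rational $q \in \cz$ with $\nu(q) \leq 1$. Let $t \to \infty$ along indices for which $q_t = q$ and $v^t$ converges, say to $v$. Then $\norm{v}_\infty = 1$ and $v \otimes q \in \Y$. Finally, the set of $z \in \X$ for which the conclusion holds is stable under scalar multiplication, and it is closed because the unit sphere of $\Real^d$ is compact. It contains all rational vectors of $\cz$, and so it equals $\X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: atomic}]
The space $\X$ is separable and satisfies statement (1), and it is infinite-dimensional by Lemma \ref{lem: nontrivial}. Statement (2) is Proposition \ref{prop: capture} with $d = 1$.
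\end{proof}

\begin{rem}
The formula $\norm{(a, x)} = \norm{a - F(x)}_\infty + \norm{x}_1$ defines a twisted sum of the kind introduced in \cite{Kal78} and \cite{Rib79}. Its quotient by the subspace of pairs $(a, 0)$ has completion $\ell^1$. The space $\X$ arises in the same way from the nearby subspace of pairs $(a, - K a)$. That $\ell^1$ has arbitrarily small perturbations which are not locally convex is known from the work of Kalton and Ostrovskii \cite{KO99}.
\end{rem}

\section{Closed Subspaces of Finite Powers} \label{sec: powers}

\subsection{The second main result}

Throughout this section, $\X$ is the space of \S \ref{subsec: space}. For a subspace $V \subseteq \Real^d$, let $V \otimes \X$ be the span of the vectors $v \otimes z$ with $v \in V$ and $z \in \X$. This is the closed subspace of $\X^d$ defined by the same linear equations that define $V$. Every Hausdorff topological vector space has closed subspaces of this form in its powers. The space $\X$ has essentially no others.

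\begin{thm} \label{thm: powers}
Let $d \in \Natural$, and let $\Y$ be a subspace of $\X^d$. The following statements are equivalent:
\begin{enumerate}
\item $\Y$ is closed.
\item $\Y = (V \otimes \X) + \mathcal E$ for a subspace $V \subseteq \Real^d$ and a finite-dimensional subspace $\mathcal E \subseteq \X^d$.
\end{enumerate}
In this case, one may take $V = \set{v \in \Real^d \such v \otimes z \in \Y \text{ for all } z \in \X}$.
\end{thm}

\begin{proof}
The sum of a closed subspace and a finite-dimensional one is closed, so $(2) \Rightarrow (1)$.

Assume (1), and define $V$ as in the statement. After a linear change of coordinates in $\Real^d$, we have $V = \Real^k \times \set{0}$. Then $\Y = \X^k \times \Y'$, where $\Y'$ is a closed subspace of $\X^{d-k}$ whose associated subspace of $\Real^{d-k}$ is trivial. It therefore suffices to show that $V \neq \set{0}$ whenever $\Y$ is infinite-dimensional.

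We use a standard argument on locally linearly dependent operators; see \cite{BS99}. For $v \in \Real^d$, let $R_v z$ be the class of $v \otimes z$ in $\X^d / \Y$. Choose $z_0 \in \X$ for which $U \dfn \set{R_w z_0 \such w \in \Real^d}$ has the largest possible dimension $r$, and choose $w_1, \ldots, w_r$ so that the vectors $R_{w_i} z_0$ form a basis of $U$. By Proposition \ref{prop: capture}, there is $v \neq 0$ with $R_v z_0 = 0$.

Suppose that $R_v z \notin U$ for some $z$. Then, for small $\lambda \neq 0$, the $r + 1$ vectors
\[
R_{w_1}(z_0 + \lambda z), \ \ldots, \ R_{w_r}(z_0 + \lambda z), \quad \lambda^{-1} R_v (z_0 + \lambda z) = R_v z
\]
are linearly independent, which contradicts the maximality of $r$. Hence $R_v$ has finite rank. Its kernel is a closed subspace of $\X$ of infinite dimension, so it equals $\X$ by Theorem \ref{thm: atomic}. This means that $v \in V$.
\end{proof}

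\subsection{Remarks on Theorems \ref{thm: atomic} and \ref{thm: powers}}

\subsubsection{Rigidity}

Every continuous linear map $T : \X \to \X$ is a multiple of the identity. Indeed, the graph of $T$ is a closed subspace of $\X^2$ of infinite dimension. By Theorem \ref{thm: powers}, there is $v \neq 0$ such that $T(v_1 z) = v_2 z$ for all $z$, and then $v_1 \neq 0$. Spaces with this property are called rigid; for earlier examples, see \cite{KR81}.

\subsubsection{Complex scalars}

The complexification of $\X$ is $\X^2$, with multiplication by $i$ given by $(z, z') \mapsto (-z', z)$ and with the quasi-norm $\sup_{\theta} \norm{z \cos \theta + z' \sin \theta}$. If $\Y$ is a closed complex subspace, then the subspace $V \subseteq \Real^2$ of Theorem \ref{thm: powers} is invariant under rotation by a right angle. It is therefore $\set{0}$ or $\Real^2$, so $\Y$ is finite-dimensional or is the whole space. Atomic quasi-Banach spaces thus exist over the complex field as well.

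\subsubsection{Weaker topologies} \label{sss: minimal}

An F-space which admits a strictly weaker Hausdorff vector topology contains a basic sequence \cite{Kal74}, \cite{KS76}. An atomic space contains none, since deleting the first term of a basic sequence leaves a sequence whose closed span is proper. Moreover, the quotient of $\X$ by a proper closed subspace is again atomic. Hence every non-zero continuous linear map $T$ from $\X$ to a Hausdorff topological vector space has finite-dimensional kernel, and induces an isomorphism of $\X / \ker T$ onto its range. In the terminology of \cite{Dre77}, $\X$ is a quotient-minimal F-space that is not locally convex.

\subsubsection{The relation with $\lz$}

For any probability space, every continuous linear map $T : \X \to \lz$ is zero. In other words, $\X$ does not even carry a non-trivial continuous \emph{random} linear functional. Otherwise, by \S \ref{sss: minimal}, the atomic quasi-Banach space $\X / \ker T$ would embed isomorphically into $\lz$. By Nikishin's theorem, a quasi-Banach space that embeds into $\lz$ embeds into $\Lb^p$ for some $p \in (0,1)$; see \cite{Nik70} and \cite{KPR84}. By Bastero's theorem \cite{Bas83}, every infinite-dimensional closed subspace of $\Lb^p$ contains a copy of $\ell^q$ for some $q$. This is impossible in an atomic space.

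In particular, no locally bounded closed subspace of $\lz$ is atomic. The arguments given here do not decide whether $\lz$ contains an atomic subspace that is not locally bounded.

\appendix

\section{Proof of Proposition \ref{prop: maps}} \label{sec: proof}

The maps $F_t$ will compare the functions $\Phi_\rho$ of one basic lattice norm and of a sequence of equivalent norms. We begin with the basic norm.

\subsection{The basic norm}

Set $n_0 \dfn 2$ and, for $j \geq 1$,
\[
\ell_j \dfn n_{j-1}^3, \qquad m_j \dfn 2^{\ell_j}, \qquad n_j \dfn (2 n_{j-1})^{\ell_j}.
\]
Each $n_j$ is even. For $j \geq 1$ we have $m_j \geq \max \set{4, j}$, $n_j \geq m_j^2$ and $m_{j+1} \geq n_j^2$. Let $N$ be a lattice norm satisfying
\begin{equation} \label{eq: N}
N(x) = \max \Big\{ \norm{x}_\infty, \ \sup_{j \geq 1} \frac{\norm{x}_{(j)}}{m_j} \Big\}, \quad \text{where } \ \norm{x}_{(j)} \dfn \sup \sum_{p} N(E_p x).
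\end{equation}
The last supremum, defined for $j \geq 0$, is over all families of at most $n_j$ successive intervals $E_p \subseteq \Natural$. To obtain $N$, start from $\norm{\cdot}_\infty$ and apply the right-hand side repeatedly. This gives an increasing sequence of lattice norms bounded by $\norm{\cdot}_1$, whose limit solves \eqref{eq: N}. The norm is a variant of Schlumprecht's \cite{Sch91}, of the mixed Tsirelson type of \cite{AD97}. The functions $\norm{\cdot}_{(j)}$ are lattice norms, they increase with $j$, and $N \leq \norm{\cdot}_{(j)} \leq m_j N$ for $j \geq 1$.

\begin{defn}
Let $j \geq 1$ and $C \geq 1$. A \textsl{$j$-triple with constant $C$} consists of vectors $y, u, g \in \czp$ with a common support such that
\[
\norm{y}_1 = 1, \qquad \norm{u}_{(j-1)} \leq C, \qquad N^*(g) \leq 1, \qquad H(y \, | \, u g) \leq 2.
\]
\end{defn}

The first lemma produces triples from a controlled number of arbitrary blocks. It follows an averaging argument of \cite{OS94}.

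\begin{lem} \label{lem: first}
Let $j \geq 1$, and let $y_1, \ldots, y_{n_j} \in \czp$ be successive vectors of $\ell^1$-norm one. There is a non-empty set $I \subseteq \set{1, \ldots, n_j}$ of even cardinality such that $|I|^{-1} \sum_{i \in I} y_i$ is the first component of a $j$-triple with constant $2$.
\end{lem}

\begin{proof}
Write $r = n_{j-1}$, $\ell = \ell_j$ and $\Phi = \Phi_N$, and keep only the first $r^\ell$ vectors. For $0 \leq p \leq \ell$, divide them into consecutive groups of size $r^p$, and call the mean of a group an average of level $p$. Let $a_p$ be $p \log r$ plus the mean value of $\Phi$ over the averages of level $p$.

Let $v$ be a maximizer for the single average of level $\ell$, and put $\lambda_i \dfn N((\supp y_i) v)$. Then $\sum_i \lambda_i \leq m_j$ by \eqref{eq: N}, and $\inner{y_i}{\log v} \leq \Phi(y_i) + \log \lambda_i$. Averaging over $i$ and using the concavity of the logarithm gives $a_\ell - a_0 \leq \log m_j = \ell \log 2$. Thus $a_p - a_{p-1} \leq \log 2$ for some $p \geq 1$. Consequently, some average $y$ of level $p$, which is the mean of $r$ successive averages $z_1, \ldots, z_r$ of level $p - 1$, satisfies
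\begin{equation} \label{eq: gain}
\Phi(y) \leq \frac{1}{r} \sum_{i=1}^r \Phi(z_i) - \log r + \log 2.
\end{equation}
The number $r^p$ of terms in $y$ is even.

Let $u_i$ be a maximizer for $z_i$ with the same support as $z_i$, and set $u \dfn r^{-1} \sum_i u_i$. Then $N(u) \leq 1$. A family of at most $r$ successive intervals cuts the vectors $u_i$ into at most $2r$ non-zero pieces in total, so $\norm{u}_{(j-1)} \leq 2$. By \eqref{eq: gain}, $\Phi(y) \leq \inner{y}{\log u} + \log 2$.

Finally, let $w$ be a maximizer for $y$, and let $g = y / w$ be as in Proposition \ref{prop: log}(2). Then $N^*(g) \leq 1$. Using the inequality $(\log \lambda)_+ \leq \log \lambda + 1 / \lambda$, valid for $\lambda > 0$, we obtain
\[
H(y \, | \, u g) \leq \inner{y}{\log w} - \inner{y}{\log u} + \inner{g}{u} \leq \log 2 + 1 \leq 2. \qedhere
\]
\end{proof}

The second lemma combines triples. It is a version of the estimates for rapidly increasing sequences in \cite{Sch91} and \cite{GM93}.

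\begin{lem} \label{lem: second}
Let $k \geq 1$. For $1 \leq i \leq n_k$, let $(y_i, u_i, g_i)$ be a $j_i$-triple with constant $C$. Assume that the supports are successive, and that
\begin{equation} \label{eq: rapid}
k < j_1 < \cdots < j_{n_k}, \qquad \norm{u_1 + \cdots + u_{i-1}}_1 \leq m_{j_i} \ \text{ for all } i.
\end{equation}
Then the vectors
\[
y \dfn \frac{1}{n_k} \sum_i y_i, \qquad u \dfn \frac{m_k}{n_k} \sum_i u_i, \qquad g \dfn \frac{1}{m_k} \sum_i g_i
\]
form a $k$-triple with constant $6 C$. Moreover,
\begin{equation} \label{eq: exact}
|\inner{g}{x}| \leq \frac{\norm{x}_{(k)}}{m_k} \ \text{ for } x \in \cz, \qquad \frac{\norm{u}_{(j)}}{m_j} \leq \frac{6 C}{m_{\min \set{j, k}}} \ \text{ for } j \geq 1, \ j \neq k.
\end{equation}
\end{lem}

\begin{proof}
The first inequality of \eqref{eq: exact} follows from $N^*(g_i) \leq 1$, and it implies $N^*(g) \leq 1$. Also, $H(y \, | \, u g)$ is the mean of the numbers $H(y_i \, | \, u_i g_i)$. It remains to estimate $u$. For an interval $I$ of $r \geq 1$ indices, write $u_I \dfn \sum_{i \in I} u_i$.

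Let $j \geq k$, and let $i_0$ be the largest index with $j_{i_0} \leq j$, if there is one. The terms before $u_{i_0}$ have total $\ell^1$-norm at most $m_j$. The term $u_{i_0}$ satisfies $\norm{u_{i_0}}_{(j)} \leq m_j N(u_{i_0}) \leq C m_j$. All other terms satisfy $\norm{u_i}_{(j)} \leq C$. Hence
\begin{equation} \label{eq: large j}
\frac{\norm{u_I}_{(j)}}{m_j} \leq C \Big( \frac{r}{m_j} + 2 \Big), \quad j \geq k.
\end{equation}

Define $\theta \in (0,1)$ by $(2 n_{k-1})^{1 - \theta} = 2$, and set $\varphi(r) \dfn C (r / m_k + 2 r^\theta)$. Let $M$ be the smallest number in $[1, \infty)$ such that $N(u_I) \leq M \varphi(|I|)$ for all $I$. In computing $\norm{u_I}_{(k-1)}$, we may assume that the intervals $E_p$ partition $\Natural$. Fewer than $n_{k-1}$ of the vectors $u_i$ meet more than one $E_p$, and each of these contributes at most $C \leq \varphi(1)$. The remaining vectors form at most $n_{k-1}$ groups of consecutive terms, one group for each $E_p$. In all, $I$ is divided into at most $2 n_{k-1}$ parts, whose sizes $r_p$ sum to $r$. By concavity, $\sum_p r_p^\theta \leq 2 r^\theta$. Therefore
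\begin{equation} \label{eq: small j}
\norm{u_I}_{(k-1)} \leq M \sum_p \varphi(r_p) \leq 2 M \varphi(r).
\end{equation}
Insert \eqref{eq: large j}, \eqref{eq: small j} and $\norm{u_I}_\infty \leq C$ into \eqref{eq: N}, and recall that $m_j \geq 4$. This gives $N(u_I) \leq \max \set{1, M/2} \varphi(r)$ for all $I$, so $M = 1$.

Since $n_k^{1 - \theta} = m_k$, we have $\varphi(n_k) = 3 C n_k / m_k$. Now \eqref{eq: small j} gives $\norm{u}_{(k-1)} \leq 6 C$, which also proves the second inequality of \eqref{eq: exact} for $j < k$. For $j > k$, \eqref{eq: large j} gives $\norm{u}_{(j)} / m_j \leq C (m_k / m_j + 2 m_k / n_k) \leq 3 C / m_k$.
\end{proof}

\subsection{The perturbed norms}

We use the coding device of \cite{GM93}, applied to supports as in \cite{Gow94}. Consider the countable collection of finite sequences of successive non-empty finite subsets of $\Natural$, including the empty sequence. For each \emph{even} $t \geq 2$, fix an injection $\sigma_t$ from this collection into the \emph{odd} integers larger than $t$, such that $\sigma_t(A_1, \ldots, A_i) \geq 12 \max A_i$ for $i \geq 1$. Define
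\begin{equation} \label{eq: special}
[x]_t \dfn \sup \sum_{i=1}^{n_t} \frac{\norm{A_i x}_{(k_i)}}{m_{k_i}}, \quad \text{where } k_i = \sigma_t(A_1, \ldots, A_{i-1}),
\end{equation}
the supremum being over all such sequences $(A_1, \ldots, A_{n_t})$. Set $N_t(x) \dfn \max \set{N(x), [x]_t}$. The $i$th term in \eqref{eq: special} is at most $N(A_i x)$. Hence $N_t$ is a lattice norm with
\[
N \leq N_t \leq \norm{\cdot}_{(t)} \leq m_t N.
\]
For $y \in \czp$ and $x \in \cz$, set
\[
\Delta_t(y) \dfn \Phi_N(y) - \Phi_{N_t}(y), \qquad G_t(x) \dfn \Delta_t(x_+) - \Delta_t(x_-).
\]
Then $0 \leq \Delta_t(y) \leq \norm{y}_1 \log m_t$, so that $|G_t(x)| \leq \norm{x}_1 \log m_t$. By Proposition \ref{prop: log}(1), $G_t$ is homogeneous, vanishes at each $e_n$, and satisfies
\begin{equation} \label{eq: defect}
\Big| G_t \Big( \sum_{i=1}^n x_i \Big) - \sum_{i=1}^n G_t(x_i) \Big| \leq 2 \log(n+1) \sum_{i=1}^n \norm{x_i}_1.
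\end{equation}
Since $[v]_t \leq \norm{v}_1 / m_{t+1}$, the norms $N$ and $N_t$ agree on vectors with at most $m_{t+1}$ non-zero coordinates. Thus, for fixed $x$, $G_t(x) = 0$ for all large $t$. It follows that
\begin{equation} \label{eq: F}
F_t \dfn G_{2t} / 3, \qquad \beta_t \dfn 41 \, n_{2t-1} \geq 2^t, \qquad t \in \Natural,
\end{equation}
satisfy statements (1) and (2) of Proposition \ref{prop: maps}.

\begin{lem} \label{lem: small}
Let $(y, u, g)$ be a $j$-triple with constant $72$, and let $|x| \leq y$. Then $|G_t(x)| \leq 8$ for all even $t$ with $2 \leq t < j$.
\end{lem}

\begin{proof}
We have $N_t(u) \leq \norm{u}_{(j-1)} \leq 72$, $N^*(g) \leq 1$ and $H(x_\pm \, | \, u g) \leq 2$. By Proposition \ref{prop: log}(3), $0 \leq \Delta_t(x_\pm) \leq 3 + \log 72 \leq 8$.
\end{proof}

\subsection{Proof of statement (3) of Proposition \ref{prop: maps}}

In this subsection, $s$ and $t$ denote even positive integers. Let $(\bx_i)$ be a normalized block sequence in $\cz^d$. Passing to a subsequence and permuting the $d$ coordinates, we may assume that $\norm{x_i^1}_1 \geq 1/d$ for all $i$. Since each $G_s$ is bounded on the $\ell^1$-unit ball, we may also assume that $\lim_i G_s(x_i^l)$ exists for all $s$ and $l$. For $c \in \cz$, write
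\[
x^l(c) \dfn \sum_i c_i x_i^l, \qquad y(c) \dfn \sum_i |c_i| \, |\bx_i|, \qquad \delta_s^l(c) \dfn G_s(x^l(c)) - \sum_i c_i G_s(x_i^l).
\]
Note that $|x^l(c)| \leq y(c)$. We say that $c$ is of \textsl{type $(j, C, B)$} if:
\begin{itemize}
\item $c$ is balanced;
\item $y(c)$ is the first component of a $j$-triple with constant $C$;
\item $|\delta_s^l(c)| \leq B n_{s-1}$ for all $l$ and all even $s \neq j$.
\end{itemize}
When $j$ is odd, the last condition covers every $s$. If $c$ is of a given type, then so is $-c$, with the same triple.

\smallskip

\noindent \emph{Step 1. For each odd $j$, there are sequences of type $(j, 2, 9)$ supported arbitrarily far to the right.}

Go so far to the right that $G_s(x_i^l)$ is within distance one of its limit for all $l$ and all $s < j$. Apply Lemma \ref{lem: first} to the next $n_j$ vectors $|\bx_i|$. Let $c$ equal $1 / |I|$ on one half of the resulting set $I$, and $-1 / |I|$ on the other half. For $s < j$, the limits cancel, so $|\sum_i c_i G_s(x_i^l)| \leq 1$; Lemma \ref{lem: small} then gives $|\delta_s^l(c)| \leq 9$. For $s > j$, \eqref{eq: defect} gives $|\delta_s^l(c)| \leq 2 n_j \leq 2 n_{s-1}$.

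\smallskip

\noindent \emph{Step 2. Let $c^{(1)}, \ldots, c^{(n_k)}$ be successive, where $c^{(i)}$ is of type $(j_i, C, B)$ with $j_i$ odd and $C \leq 12$. If their triples satisfy \eqref{eq: rapid}, then their mean $c$ is of type $(k, 6C, B + 16)$.}

The sequence $c$ is balanced, and Lemma \ref{lem: second} provides its triple. We have
\begin{equation} \label{eq: chain}
\delta_s^l(c) = \frac{1}{n_k} \sum_i \delta_s^l(c^{(i)}) + \Big[ G_s(x^l(c)) - \frac{1}{n_k} \sum_i G_s(x^l(c^{(i)})) \Big].
\end{equation}
The first term has absolute value at most $B n_{s-1}$. For $s < k$, the bracket has absolute value at most $16$ by Lemma \ref{lem: small}. For $s > k$, it has absolute value at most $2 n_k \leq 2 n_{s-1}$ by \eqref{eq: defect}.

\smallskip

\noindent \emph{Step 3. For each odd $k$, there are sequences of type $(k, 12, 25)$, supported arbitrarily far to the right, whose triples satisfy \eqref{eq: exact} with $C = 2$.}

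Choose $n_k$ successive sequences by Step 1. At each stage, take the odd integer $j_i$ large enough for \eqref{eq: rapid} to hold. Then apply Step 2.

\smallskip

\noindent \emph{Step 4. For each even $t$, there is a sequence $c$ of type $(t, 72, 41)$ such that}
\begin{equation} \label{eq: big}
\delta_t^1(c) \geq \frac{\log m_t}{2d} - 24 - 25 n_{t-1}.
\end{equation}

We choose sequences $c^{(i)}$ and sets $A_i$ recursively, for $1 \leq i \leq n_t$. Set $k_i \dfn \sigma_t(A_1, \ldots, A_{i-1})$. By Step 3, take $c^{(i)}$ of type $(k_i, 12, 25)$, with a triple $(y_i, u_i, g_i)$ supported to the right of all earlier sets. Changing the sign of $c^{(i)}$ if necessary, we may assume that the positive part of $x^1(c^{(i)})$ has $\ell^1$-norm at least $1 / (2d)$. Let $P_i$ be the support of this positive part. Choose an integer $b_i$ larger than $k_i$ and than $\max \supp y_i$, and set $A_i \dfn P_i \cup \set{b_i}$.

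Since $\norm{u_i}_\infty \leq 12$, for $i \geq 2$ we have
\[
\norm{u_1 + \cdots + u_{i-1}}_1 \leq 12 b_{i-1} \leq k_i \leq m_{k_i}.
\]
Also, $t < k_{i-1} < b_{i-1} < k_i$. Thus \eqref{eq: rapid} holds with $k = t$ and $j_i = k_i$. By Step 2, the mean $c$ of the sequences $c^{(i)}$ is of type $(t, 72, 41)$, with triple
\[
y = y(c), \qquad u = \frac{m_t}{n_t} \sum_i u_i, \qquad g = \frac{1}{m_t} \sum_i g_i.
\]
Put $x \dfn x^1(c)$ and $P \dfn \bigcup_i P_i = \supp x_+$. Then $\norm{x_+}_1 \geq 1 / (2d)$. We show that $\Delta_t$ is large at $x_+$ and small at $x_-$.

For the positive part, the first inequality of \eqref{eq: exact} gives, for every $v \in \cz$,
\[
\inner{P g}{v} = \frac{1}{m_t} \sum_i \inner{g_i}{A_i v} \leq \frac{1}{m_t} \sum_i \frac{\norm{A_i v}_{(k_i)}}{m_{k_i}} \leq \frac{[v]_t}{m_t}.
\]
Hence $N_t^*(P g) \leq 1 / m_t$. We also have $N(u) \leq 72$ and $H(x_+ \, | \, u \cdot P g) \leq 2$. Proposition \ref{prop: log}(3) now yields
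\begin{equation} \label{eq: plus}
\Delta_t(x_+) \geq \norm{x_+}_1 \log m_t - 3 - \log 72 \geq \frac{\log m_t}{2d} - 8.
\end{equation}

For the negative part, set $u' \dfn u - P u$. This vector agrees with $u$ on $\supp x_-$, and it vanishes on every $A_i$. We claim that $[u']_t \leq 24$. Take any sequence $(A'_1, \ldots, A'_{n_t})$ allowed in \eqref{eq: special}, with associated integers $k'_i$. If it coincides with $(A_1, \ldots, A_{n_t})$, the corresponding sum is zero. Otherwise, let $p$ be the first index with $A'_p \neq A_p$. The terms with $i < p$ vanish. Since $\sigma_t$ is injective, an equality $k'_i = k_r$ with $i \geq p$ can only occur for $i = r = p$. For this pair, $\norm{u_r}_{(k'_i)} / m_{k'_i} \leq N(u_r) \leq 12$. For all other pairs with $i \geq p$, the second inequality of \eqref{eq: exact} bounds the same quotient by $12 / m_{t+1}$. Therefore
\[
\sum_{i=1}^{n_t} \frac{\norm{A'_i u'}_{(k'_i)}}{m_{k'_i}} \leq \frac{m_t}{n_t} \sum_{i = p}^{n_t} \sum_{r=1}^{n_t} \frac{\norm{u_r}_{(k'_i)}}{m_{k'_i}} \leq 12 + \frac{12 n_t^2}{m_{t+1}} \leq 24,
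\]
which proves the claim. It follows that $N_t(u') \leq 72$. Since $N^*(g) \leq 1$ and $H(x_- \, | \, u' g) \leq 2$, Proposition \ref{prop: log}(3) gives
\begin{equation} \label{eq: minus}
\Delta_t(x_-) \leq 3 + \log 72 \leq 8.
\end{equation}

By \eqref{eq: plus} and \eqref{eq: minus}, $G_t(x) \geq (\log m_t) / (2d) - 16$. On the other hand, $|\delta_t^1(c^{(i)})| \leq 25 n_{t-1}$, and $|G_t(x^1(c^{(i)}))| \leq 8$ by Lemma \ref{lem: small}, because $k_i > t$. Identity \eqref{eq: chain} with $s = k = t$ now proves \eqref{eq: big}.

\smallskip

To conclude, recall that $\log m_t = n_{t-1}^3 \log 2$. The sequence $c$ produced in Step 4 for the index $t$ satisfies $|\delta_s^l(c)| \leq 41 n_{s-1}$ for all $l$ and all even $s \neq t$. By \eqref{eq: big}, $\delta_t^1(c) / n_{t-1}^2$ tends to infinity with $t$. In view of \eqref{eq: F}, this proves statement (3) of Proposition \ref{prop: maps}. \qed

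\end{document}
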